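\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lmm}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{varthm}{Theorem}
\renewcommand{\thevarthm}{\Alph{varthm}}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{ntt}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Co}{\mathbb C}
\newcommand{\Oh}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\Lin}{\mathrm{Lin}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}

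\title{On the automorphism groups of smooth Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Hurwitz bound for Fano varieties. If $\X$ is a smooth complex Fano variety of dimension $n\geq 2$, then $\aut(\X)$ has at most $n^{Cn}(-K_\X)^n$ connected components, where $C$ is an absolute constant. In Picard rank~$1$ the bound becomes $n^{Cn}$. Apart from the value of $C$, neither factor can be improved, even when $\aut(\X)$ is finite. We also show that every finite group acting on $\X$ has an orbit of length at most $n^{Cn}$. The main tool is a count of log canonical centres on a free quotient of the product of a variety with its complex conjugate.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
All varieties are irreducible and defined over $\Co$. Line bundles are written additively.

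Let $\X$ be a smooth Fano variety of dimension $n\geq 2$. The positive integer $(-K_\X)^n$ is its \emph{anticanonical degree}. The group $\aut(\X)$ is linear algebraic, so its \emph{component group}
$$\pi_0\aut(\X)=\aut(\X)/\aut^0(\X)$$
is finite. When $\aut(\X)$ is finite, the two groups coincide.

Konovalov~\cite{Kon24} bounded $|\aut(\X)|$ for most families of smooth Fano threefolds of Picard rank~$1$, treating the families of the classification one at a time. In this paper we ask how large $\pi_0\aut(\X)$ can be in arbitrary dimension and for arbitrary Picard rank, where no classification is available.

The model for an answer is the Hurwitz bound $84(g-1)$ for curves. Hacon, McKernan and Xu~\cite{HMX13} extended it to varieties of general type: the order of the birational automorphism group is at most the canonical volume times a constant depending on the dimension. They do not estimate this constant. For Fano varieties, boundedness~\cite{KMM92} shows that $|\pi_0\aut(\X)|$ is bounded in each dimension. However, the direct estimate, by B\'ezout's theorem in the projective linear group of a plurianticanonical embedding, is doubly exponential in $n$ already in Picard rank~$1$.

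We prove the following.

\begin{varthm}\label{theorem:A}
There is an absolute constant $C$ with the following property. Let $\X$ be a smooth Fano variety of dimension $n\geq 2$.
\begin{enumerate}
\item We have $|\pi_0\aut(\X)|\leq n^{Cn}\cdot(-K_\X)^n$, see Corollary~\ref{corollary: hurwitz}.
\item If $\X$ has Picard rank $1$ or admits a K\"ahler--Einstein metric, then $|\pi_0\aut(\X)|\leq n^{Cn}$, see Corollary~\ref{corollary: rank one}.
\end{enumerate}
\end{varthm}

The proof goes through a fixed point theorem in which the degree does not appear.

\begin{varthm}\label{theorem:B}
There is an absolute constant $C$ such that every finite group acting on a smooth Fano variety of dimension $n\geq 2$ has an orbit of length at most $n^{Cn}$, see Proposition~\ref{proposition: orbit}.
\end{varthm}

The Fermat hypersurface of degree $n+1$ in $\PP^{n+1}$ has anticanonical degree $n+1$ and exactly $(n+1)^{n+1}(n+2)!$ automorphisms. So the factor $n^{Cn}$ in Theorem~\ref{theorem:A} is needed. In particular, the logarithm of the largest order of a finite automorphism group of a smooth Fano $n$-fold of Picard rank~$1$ has the order of magnitude $n\log n$. For large Picard rank the answer is different, and the second factor is needed as well.

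\begin{varthm}\label{theorem:C}
For every $k\geq 1$ there is a smooth Fano variety $\X$ of dimension $n=5k+14$ such that $\aut(\X)$ is finite,
$$|\aut(\X)|\geq 2^{k(k-1)},\quad\text{and}\quad |\aut(\X)|\geq (6n)^{-n}(-K_\X)^n,$$
see Corollary~\ref{corollary: examples}. Hence $(-K_\X)^n$ cannot be replaced in Theorem~\ref{theorem:A}(1) by $((-K_\X)^n)^{1-\varepsilon}$ for any $\varepsilon>0$.
\end{varthm}

To our knowledge, the closest earlier results are these. For hypersurfaces, the largest automorphism groups were determined by Yang, Yu and Zhu~\cite{YYZ} and by Esser and Li~\cite{EL}. Prokhorov and Shramov~\cite{PS16}, using the boundedness theorem later proved by Birkar~\cite{Bir21}, showed that a finite group acting on a rationally connected variety has an orbit of length bounded in terms of the dimension; their bound is not explicit. Mundet i Riera~\cite{Mun18} proved fixed point theorems for finite $p$-groups acting on symplectic manifolds, with constants depending on the cohomology. For \emph{abelian} $p$-groups acting on smooth projective rationally connected $n$-folds, Koll\'ar and Zhuang~\cite[Proposition~8]{KZ} found an orbit of length at most $p^{n/(p-1)}$. Their method does not extend to non-abelian groups, see Example~14, ibid. Haution~\cite{Hau26} obtains faithful representations of non-abelian $p$-groups from Chern numbers, and fixed points when the dimension is small compared with the group.

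We make no attempt to optimise $C$. For $n=3$ our inequalities are far weaker than the divisibility bounds of~\cite{Kon24}. We do not know whether the bound in Theorem~\ref{theorem:B} can be lowered to $C^n$. Theorems~\ref{theorem:A} and~\ref{theorem:B} depend on the classification of finite simple groups, through Theorem~\ref{theorem: groups}(1) and Lemma~\ref{lemma: order}.

\smallskip

Here is an outline of the argument. An abelian group with a fixed point meets at most $n^{Cn}(-K_\X)^n$ components of $\aut(\X)$, by B\'ezout's theorem. So Theorem~\ref{theorem:A} follows from Theorem~\ref{theorem:B} and Jordan's theorem. The same reduction appears for varieties of general type in~\cite{Zha07}.

The heart of Theorem~\ref{theorem:B} is the case of a nilpotent group $H$ acting on a polarised variety $(Z,B)$. As in~\cite{PS16}, we lower the dimension by passing to a log canonical centre $W$. Our centres are not invariant, and we have to count their translates. For this we would like to divide by a maximal normal subgroup $N$ acting freely. The obstacle is that $N$ acts on $B$ only projectively, so $B$ need not descend. We therefore pass to $Z\times\overline Z$, where $\overline Z$ is the complex conjugate variety. There the two projective multipliers cancel. A vanishing theorem on $(Z\times\overline Z)/N$ then gives
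$$[H:H_W]\cdot h^0(W,\kappa B)^2\leq h^0(Z,\kappa B)^2$$
with $\kappa$ polynomial in $n$, and these inequalities telescope. Finally, we remove the dependence on the degree by starting from an invariant subvariety of small degree, found by a method of Zhuang~\cite{Zhu21}.

\smallskip

Section~\ref{section: prelim} collects what we need from birational geometry and group theory. Sections~\ref{section: abelian} and~\ref{section: nilpotent} treat abelian and nilpotent groups, and Section~\ref{section: subvariety} constructs the invariant subvariety. Theorems~\ref{theorem:A} and~\ref{theorem:B} are proved in Section~\ref{section: general}, and Theorem~\ref{theorem:C} in Section~\ref{section: examples}.

\section{Preliminaries}\label{section: prelim}
In Sections~\ref{section: prelim}--\ref{section: general} we fix an integer $n\geq 2$. The symbol $n^{O(n)}$ stands for a number at most $n^{cn}$, where $c$ is an absolute constant. If a group $H$ acts on a variety and $W$ is a subvariety, then $H_W$ is the subgroup which maps $W$ to itself.

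\subsection{Log canonical centres}
A \emph{pair} $(Z,\Delta)$ consists of a normal projective variety $Z$ and an effective $\Q$-divisor $\Delta$ such that $K_Z+\Delta$ is $\Q$-Cartier. We use the usual abbreviations klt and lc. An \emph{lc centre} of an lc pair is the image in $Z$ of a divisor over $Z$ with log discrepancy zero.

\begin{thm}\label{theorem: centres}
Let $(Z,\Delta)$ be an lc pair.
\begin{enumerate}
\item Every irreducible component of the intersection of two lc centres is an lc centre.
\item Let $S$ be a reduced union of lc centres, and let $L$ be a line bundle such that $L-K_Z-\Delta$ is ample. Then $H^i(Z,\mathcal I_S\otimes L)=0$ for $i>0$.
\item A minimal lc centre $W$ is normal, and there is a klt pair $(W,\Delta_W)$ with $K_W+\Delta_W\sim_\Q (K_Z+\Delta)|_W$.
\end{enumerate}
\end{thm}

\begin{proof}
These results are due to Kawamata, Ambro, Fujino and Gongyo. See \cite[Theorems~9.1 and~11.1]{Fuj11} and~\cite[Theorem~4.1]{FG12}.
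\end{proof}

We also use triples $(Z,\Delta,\fa^c)$, where $(Z,\Delta)$ is klt, $\fa\neq 0$ is an ideal sheaf, and $c>0$ is rational. We recall two standard facts, see~\cite[Chapter~9]{Laz04}. First, if $\fa\neq\Oh_Z$, then the log canonical threshold $\lct(Z,\Delta;\fa)$ is rational, and it is at most $\dim Z$ by Skoda's theorem. Second, suppose that the triple is lc and $\fa\otimes L$ is globally generated. Let $D$ be $c/m$ times the sum of the divisors of $m>c$ general sections of $\fa\otimes L$. Then $D\sim_\Q cL$, and $(Z,\Delta+D)$ is an lc pair with the same lc centres as the triple. In this way Theorem~\ref{theorem: centres} applies to triples.

\subsection{Polarised varieties}
\begin{dfn}
Let $L$ be an ample line bundle on a normal projective variety $Z$, and let $a\geq 0$ be an integer. We say that $(Z,L)$ has \emph{level} $a$ if there is a klt pair $(Z,\Delta)$ such that $aL-K_Z-\Delta$ is ample. Level $0$ means that $Z$ is \emph{of Fano type}.
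\end{dfn}

If a finite group acts on $Z$ and preserves the class of $L$, then we can make $\Delta$ invariant by averaging it over the group.

\begin{lmm}\label{lemma: very ample}
Suppose that $(Z,L)$ has level $a$ and $\dim Z\leq e$. Then $H^i(Z,mL)=0$ for $i>0$ and $m\geq a$. Moreover, $mL$ is very ample for $m\geq (e+2)(a+e^2+1)$.
\end{lmm}

\begin{proof}
The first part is the Kawamata--Viehweg vanishing theorem. Set $m_0=a+e^2+1$ and $R=m_0L-K_Z-\Delta$. Then $R$ is ample, and $R^j\cdot V>\binom{e+1}{2}^j$ for every subvariety $V$ of dimension $j>0$. Under these conditions $m_0L$ is globally generated, by Koll\'ar's version of the Angehrn--Siu theorem for klt pairs~\cite[Theorem~5.8]{Kol97}. For $m\geq(e+2)m_0$, the bundle $(m-m_0)L$ is $0$-regular with respect to $m_0L$. Hence $mL$ is very ample by~\cite[Example~1.8.22]{Laz04}.
\end{proof}

\begin{ntt}\label{notation: lin}
Set $\mu=n(n+2)(n^2+1)$. Let $Z$ be of Fano type, $\dim Z\leq n$, and let $L$ be an ample line bundle on $Z$. We embed $Z$ by the complete linear system $|\mu L|$ and write $\Lin(Z,L)$ for the stabiliser of $Z$ in the projective linear group. This linear algebraic group consists of all automorphisms of $Z$ preserving the class of $\mu L$. In particular, $\Lin(\X,-K_\X)=\aut(\X)$ for a smooth Fano variety $\X$.
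\end{ntt}

\begin{lmm}\label{lemma: equations}
In this embedding, $Z$ is cut out by forms of degree $n+1$.
\end{lmm}

\begin{proof}
Write $\mu L=nB$. By Lemma~\ref{lemma: very ample}, $B$ is very ample and $nB$ is $0$-regular with respect to $B$. By Mumford's theorem~\cite[Theorem~1.8.5]{Laz04}, the maps $H^0(nB)\otimes H^0(jB)\to H^0((n+j)B)$ are surjective for $j\geq 0$. So the embedding is projectively normal, and $H^1(\mathcal I_Z(n))=0$. We also have $H^i(Z,\Oh_Z(n-i))=0$ for $i>0$, because $\dim Z\leq n$. Therefore $\mathcal I_Z$ is $(n+1)$-regular, and $\mathcal I_Z(n+1)$ is globally generated.
\end{proof}

\subsection{Finite groups}
A \emph{section} of a group is a quotient of a subgroup. Recall that a finite group acting faithfully on a variety with a fixed point acts faithfully on the Zariski tangent space at this point.

\begin{thm}\label{theorem: groups}
$\quad$
\begin{enumerate}
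\item For $m\geq 71$, every finite subgroup of $GL_m(\Co)$ has an abelian subgroup of index at most $(m+1)!$. In particular, every finite subgroup of $GL_{31n}(\Co)$ has an abelian subgroup of index $n^{O(n)}$.
\item Every linear algebraic group has a finite subgroup meeting all of its connected components.
\item Let $G$ be a finite group acting faithfully on a variety $Z$ of Fano type with $\dim Z\leq n$. If $(\Z/2)^r$ is a section of $G$, then $r\leq 2n$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Collins's form of Jordan's theorem~\cite{Col07}, and part (2) is~\cite[Lemme~5.11]{BS64}. In part (3), $Z$ is rationally connected by~\cite{Zha06}. A section $G_1/G_2$ acts faithfully on an equivariant resolution of $Z/G_2$, which is again rationally connected. By~\cite[Corollary~11]{KZ}, an abelian $2$-group acting faithfully on such a variety has rank at most twice the dimension.
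\end{proof}

\begin{lmm}\label{lemma: lift}
Let $G\to G'$ be a surjection of finite groups. Then every nilpotent subgroup $Q\subset G'$ is the image of a nilpotent subgroup of $G$.
\end{lmm}

\begin{proof}
Let $H\subset G$ be a minimal subgroup with image $Q$. The kernel of $H\to Q$ lies in every maximal subgroup of $H$. So $H$ is nilpotent modulo its Frattini subgroup, and hence nilpotent.
\end{proof}

The next lemma is a routine consequence of known results.

\begin{lmm}\label{lemma: order}
There is an absolute constant $c$ with the following property. Let $G$ be a finite group whose nilpotent subgroups have order at most $\nu$ and which has no section $(\Z/2)^{2n+1}$. Then $|G|\leq \nu^c\,(2n)!\,(7n)!$.
\end{lmm}

\begin{proof}
Let $R$ be the solvable radical of $G$, and let $F$ and $\Phi$ be the Fitting and Frattini subgroups of $R$. By Gasch\"utz's theorem, $R/F$ acts faithfully and completely reducibly on $F/\Phi$. The P\'alfy--Wolf theorem~\cite[Theorem~3.5]{MW93} gives $|R/F|\leq |F/\Phi|^{9/4}$. Hence $|R|\leq\nu^{13/4}$.

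The socle of $G/R$ is a product $T_1\times\dots\times T_t$ of non-abelian simple groups, and its centraliser is trivial. Thus
$$|G/R|\leq t!\prod_{i=1}^t|\aut(T_i)|.$$
Each $T_i$ has even order, so $t\leq 2n$. The alternating group $\mathfrak A_m$ with $m\geq 7$ has $m!$ automorphisms, and it contains an elementary abelian $2$-group of rank $2\lfloor m/4\rfloor\geq 2m/7$. So the degrees $m$ of such factors add up to at most $7n$, and these factors contribute at most $(7n)!$ to the product.

Every other factor $T_i$ has a Sylow subgroup $P_i$ with $|\aut(T_i)|\leq|P_i|^{c_0}$, where $c_0$ is absolute. Indeed, apart from finitely many groups, $T_i$ is of Lie type. Then $|\mathrm{Out}(T_i)|\leq |T_i|\leq |P_i|^3$ for a Sylow subgroup $P_i$ in the defining characteristic. The direct product of the groups $P_i$ is nilpotent, so it has order at most $\nu$ by Lemma~\ref{lemma: lift}. These factors therefore contribute at most $\nu^{c_0}$.
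\end{proof}

\section{Abelian groups}\label{section: abelian}
The use of eigenvectors and B\'ezout's theorem to bound abelian groups of automorphisms is classical, see~\cite{CS95,Sza96,Xia96}. We need a version which is linear in the degree and allows a non-trivial identity component.

\begin{prop}\label{proposition: abelian}
Let $Z$ be a variety of Fano type of dimension $d\leq n$ with an ample line bundle $L$. Let $A\subset\Lin(Z,L)$ be a finite abelian subgroup which fixes a point of $Z$. Then the image of $A$ in $\pi_0\Lin(Z,L)$ has order at most $((n+1)\mu)^d L^d$.
\end{prop}

\begin{proof}
Lift each element of $A$ to the linear transformation which is the identity on the line over the fixed point. This lift is a homomorphism, so we may choose homogeneous coordinates in which $A$ is diagonal. Let $T$ be the diagonal torus of the projective linear group. Let $D\subset T$ be the common kernel of the characters $x^\alpha/x^\beta$, where $x^\alpha$ and $x^\beta$ run through the pairs of monomials of degree $n+1$ with the same $A$-weight. Then $A\subset D$.

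A diagonal matrix representing an element of $D$ acts by a scalar on each $A$-weight space of forms of degree $n+1$. Hence it preserves every $A$-invariant space of such forms. By Lemma~\ref{lemma: equations}, we get $D\subset\Lin(Z,L)$. So it is enough to bound $|\pi_0D|$.

Choose a point $p\in Z$ whose coordinates are all non-zero. Let $S\subset Z$ be the common zero locus of the forms $p^\beta x^\alpha-p^\alpha x^\beta$, with $\alpha,\beta$ as above. The part of $S$ on which no coordinate vanishes is the orbit $Dp\cong D$. So $S$ has at least $|\pi_0D|$ irreducible components. On the other hand, $S$ is a linear section of $Z$ in the Veronese embedding of degree $n+1$. By B\'ezout's theorem~\cite[Example~8.4.2]{Ful98}, it has at most $((n+1)\mu)^dL^d$ irreducible components.
\end{proof}

\section{Nilpotent groups}\label{section: nilpotent}
Set $\kappa=48(n+1)^4$. Throughout this section, $(Z,B)$ is a polarised variety of dimension $d$ and level $a$, the bundle $B$ is very ample, and
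\begin{equation}\label{equation: budget}
a+2nd\leq 2n^2.
\end{equation}
In particular, $d\leq n$ and $a\leq 2n^2$. Let $H\subset\aut(Z)$ be a finite nilpotent subgroup which preserves the class of $B$. We fix an $H$-invariant $\Delta$ such that $(Z,\Delta)$ is klt and $aB-K_Z-\Delta$ is ample.

A bar denotes base change by complex conjugation. Thus $H$ acts on the variety $\overline Z$, and we let it act diagonally on $Z\times\overline Z$.

\begin{lmm}\label{lemma: linearisation}
The line bundle $B\boxtimes\overline B$ admits an $H$-linearisation.
\end{lmm}

\begin{proof}
Consider the lifts of elements of $H$ to $B$ which act on $H^0(Z,B)$ with determinant $1$. They form a central extension $\widetilde H$ of $H$ by a finite group of roots of unity. The group $\widetilde H$ acts on $B\boxtimes\overline B$, and a root of unity $\zeta$ acts as $\zeta\overline\zeta=1$.
\end{proof}

Let $N\subset H$ be maximal among the normal subgroups acting freely on $Z$. The quotient map
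$$q\colon Z\times\overline Z\to Y=(Z\times\overline Z)/N$$
is \'etale. By Lemma~\ref{lemma: linearisation}, $B\boxtimes\overline B=q^*M$ for an ample $H/N$-linearised line bundle $M$. The product of the klt pairs $(Z,\Delta)$ and $(\overline Z,\overline\Delta)$ descends to a klt pair $(Y,\Delta_Y)$, and $aM-K_Y-\Delta_Y$ is ample. So $(Y,M)$ has level $a$. Euler characteristics are multiplicative in finite \'etale covers~\cite[Example~18.3.9]{Ful98}. Together with the K\"unneth formula and Lemma~\ref{lemma: very ample}, this gives
\begin{equation}\label{equation: chi Y}
\chi(Y,\kappa M)=\frac{h^0(Z,\kappa B)^2}{|N|}.
\end{equation}

In the next three lemmas we assume that $N\neq H$. Since $H/N$ is nilpotent, its centre is non-trivial. By the maximality of $N$, the preimage of this centre in $H$ does not act freely on $Z$. So there is a central element $z\neq 1$ of $H/N$ such that some element of the coset $z\subset H$ has a fixed point.

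For $g\in z$, let $\fa_g\neq 0$ be the ideal of the fixed point scheme $Z^g$. It is the pullback of the ideal of the diagonal under $(\mathrm{id},g)$. As $B$ is very ample and $g^*B\cong B$, the sheaf $\fa_g\otimes 2B$ is globally generated. Set
$$c=\min_{g\in z}\,\lct(Z,\Delta;\fa_g),$$
where the threshold of the unit ideal is $\infty$. Then $0<c\leq n$. Choose $g_0\in z$ at which the minimum is attained, and a minimal lc centre $W$ of $(Z,\Delta,\fa_{g_0}^c)$. We have $W\subset Z^{g_0}$, so $\dim W<d$. By Theorem~\ref{theorem: centres}(3), $(W,B|_W)$ has level $a+2n$. Hence it again satisfies~\eqref{equation: budget}.

For $h\in H$, the translate $hW$ is a minimal lc centre of $(Z,\Delta,\fa_{g}^c)$ with $g=hg_0h^{-1}$. Note that $g\in z$, because $z$ is central.

\begin{lmm}\label{lemma: disjoint}
Distinct translates of $W$ are disjoint.
\end{lmm}

\begin{proof}
Suppose that $hW$ meets $h'W$. Then the elements $hg_0h^{-1}$ and $h'g_0h'^{-1}$ of the coset $z$ have a common fixed point. They differ by an element of $N$, which acts freely, so they are equal. Thus $hW$ and $h'W$ are minimal lc centres of the same lc triple. They coincide by Theorem~\ref{theorem: centres}(1).
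\end{proof}

Let $\fb$ be the ideal of the fixed point scheme $Y^z$.

\begin{lmm}\label{lemma: doubled centres}
The triple $(Y,\Delta_Y,\fb^{2c})$ is lc. For every $h\in H$, the subvariety $q(hW\times\overline{hW})$ is one of its lc centres.
\end{lmm}

\begin{proof}
Since $q$ is an $N$-torsor, the scheme $q^{-1}(Y^z)$ is the disjoint union of the schemes $Z^g\times\overline{Z^g}$, $g\in z$. Since $q$ is \'etale, we may work on the product pair $Z\times\overline Z$ with the ideal $\fa_g+\overline{\fa_g}$, for one $g\in z$ at a time.

The triple $(Z,\Delta,\fa_g^c)$ is lc, and so is its conjugate. Taking the product of two log resolutions, we see that the product pair with $\fa_g^c\cdot\overline{\fa_g}{}^c$ is lc. For every divisorial valuation $v$ on the product we have
$$2c\cdot v(\fa_g+\overline{\fa_g})=2c\cdot\min\{v(\fa_g),v(\overline{\fa_g})\}\leq c\cdot v(\fa_g)+c\cdot v(\overline{\fa_g}).$$
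This proves the first assertion.

Now let $g=hg_0h^{-1}$. There is a smooth prime divisor $E$ on a log resolution $Z'\to Z$ which has image $hW$ and whose log discrepancy with respect to $(Z,\Delta)$ is $c\cdot\ord_E\fa_g$. Blow up $E\times\overline E$ in $Z'\times\overline{Z'}$. The exceptional divisor has image $hW\times\overline{hW}$, and its log discrepancy with respect to the product pair is $2c\cdot\ord_E\fa_g$. The ideal $\fa_g+\overline{\fa_g}$ has order $\ord_E\fa_g$ along it. So its log discrepancy with respect to the triple is zero.
\end{proof}

\begin{lmm}\label{lemma: count}
We have $[H:H_W]\cdot h^0(W,\kappa B)^2\leq h^0(Z,\kappa B)^2$.
\end{lmm}

\begin{proof}
Set $b=(2n+2)(6n^2+1)$. Since $\dim Y\leq 2n$ and $a\leq 2n^2$, the bundle $bM$ is very ample by Lemma~\ref{lemma: very ample}. So $\fb\otimes 2bM$ is globally generated. We may therefore replace the triple of Lemma~\ref{lemma: doubled centres} by an lc pair $(Y,\Delta_Y+D)$ with $D\sim_\Q 4cbM$. We have
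$$a+4cb\leq 2n^2+4nb=48n^4+48n^3+10n^2+8n\leq\kappa,$$
so $\kappa M-K_Y-\Delta_Y-D$ is ample.

Let $S\subset Y$ be the reduced union of the centres $q(hW\times\overline{hW})$, $h\in H$. By Theorem~\ref{theorem: centres}(2),
$$\chi(Y,\kappa M)-\chi(S,\kappa M)=h^0(Y,\mathcal I_S\otimes\kappa M)\geq 0.$$
By Lemma~\ref{lemma: disjoint}, the scheme $q^{-1}(S)$ is the disjoint union of $[H:H_W]$ translates of $W\times\overline W$. It is an \'etale cover of $S$ of degree $|N|$. As in~\eqref{equation: chi Y}, we obtain
$$\chi(S,\kappa M)=\frac{[H:H_W]\cdot h^0(W,\kappa B)^2}{|N|}.$$
Comparing this with~\eqref{equation: chi Y} proves the lemma.
\end{proof}

\begin{prop}\label{proposition: nilpotent}
The group $H$ has an orbit in $Z$ of length at most $h^0(Z,\kappa B)^2$.
\end{prop}

\begin{proof}
We use induction on $d$. Suppose that $N=H$, which includes the case $d=0$. Then $|H|$ divides the positive integer $h^0(Z,\kappa B)^2$ by~\eqref{equation: chi Y}, and any orbit will do. Otherwise we apply the induction hypothesis to the image of $H_W$ in $\aut(W)$. We get a point $x\in W$ whose $H_W$-orbit has length at most $h^0(W,\kappa B)^2$. By Lemma~\ref{lemma: count}, the $H$-orbit of $x$ has length at most $h^0(Z,\kappa B)^2$.
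\end{proof}

\begin{cor}\label{corollary: nilpotent}
Let $Z$ be a variety of Fano type of dimension $d\leq n$ with an ample line bundle $L$. Then every finite nilpotent subgroup of $\Lin(Z,L)$ has an orbit in $Z$ of length at most $n^{O(n)}(L^d)^2$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{proposition: nilpotent} with $a=0$ and $B=\mu L$. The degree of a non-degenerate projective variety exceeds its codimension, so $h^0(Z,\kappa B)\leq(\kappa\mu)^dL^d+d$.
\end{proof}

\begin{rmk}
The square in Proposition~\ref{proposition: nilpotent} cannot be replaced by a smaller power. Let $Z$ be an elliptic curve and $\deg B=e\geq 3$. The translations by $e$-torsion points preserve the class of $B$. Their orbits have length $e^2$, whereas $h^0(Z,\kappa B)=\kappa e$.
\end{rmk}

\section{An invariant subvariety of small degree}\label{section: subvariety}
Let $(Z,\Delta)$ be a klt pair of positive dimension with an ample line bundle $L$, and let $m$ be such that $mL$ is very ample. A divisor \emph{of $m$-basis type} is a $\Q$-divisor
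$$D=\frac{1}{mr}\sum_{i=1}^r\mathrm{div}(s_i)\sim_\Q L,$$
where $s_1,\dots,s_r$ is a basis of $H^0(Z,mL)$. Following Fujita and Odaka~\cite{FO18}, we let $\delta_m$ be the minimum of $\lct(Z,\Delta;D)$ over all such $D$. The minimum exists and is rational, since the threshold takes finitely many values in an algebraic family. The next lemma is the version for a fixed $m$ of Zhuang's uniqueness theorem for minimal destabilising centres~\cite{Zhu21}, and the proof follows his idea.

\begin{lmm}\label{lemma: unique centre}
Suppose that $-(K_Z+\Delta+\delta_mL)$ is ample. Let $\mathcal S$ be the set of all lc centres of the lc pairs $(Z,\Delta+\delta_mD)$, where $D$ runs through the divisors of $m$-basis type. Then $\mathcal S$ has a unique minimal element.
\end{lmm}

\begin{proof}
Let $W_1,W_2\in\mathcal S$ be minimal. For $j=1,2$, choose a divisor $D_j$ of $m$-basis type and a divisor $E_j$ over $Z$ with image $W_j$ and log discrepancy zero for $(Z,\Delta+\delta_mD_j)$. The valuations $\ord_{E_1}$ and $\ord_{E_2}$ define two filtrations of $H^0(Z,mL)$. Choose a basis compatible with both, and let $D$ be its divisor.

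A basis compatible with $\ord_{E_j}$ maximises $\sum_i\ord_{E_j}(s_i)$. So $\ord_{E_j}D\geq\ord_{E_j}D_j$, and both $W_1$ and $W_2$ are lc centres of the lc pair $(Z,\Delta+\delta_mD)$. Theorem~\ref{theorem: centres}(2) gives $H^1(Z,\mathcal I_{W_1\cup W_2})=0$, so $W_1\cup W_2$ is connected. By Theorem~\ref{theorem: centres}(1), a component of $W_1\cap W_2$ belongs to $\mathcal S$. Hence $W_1=W_2$.
\end{proof}

\begin{prop}\label{proposition: subvariety}
Let a finite group $G$ act on a smooth Fano variety $\X$ of dimension at most $n$, and set $L=-K_\X$. Then there is a $G$-invariant subvariety $Z\subset\X$ of Fano type, possibly a point, such that $L^{\dim Z}\cdot Z\leq 2(2n^2)^n$.
\end{prop}

\begin{proof}
Consider the $G$-invariant normal subvarieties $Z\subset\X$ for which there is a klt pair $(Z,\Delta)$ with
$$-(K_Z+\Delta)\sim_\Q\lambda L|_Z,\qquad \lambda\geq\frac{\dim Z}{n}.$$
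The variety $\X$ is one of them. Choose one of the smallest dimension $d$. We may assume that $d>0$ and, after averaging, that $\Delta$ is $G$-invariant.

We claim that $\delta_m\geq 1/n$ for all large $m$. Suppose that $\delta_m<1/n$. Then $\delta_m<\lambda$, so Lemma~\ref{lemma: unique centre} applies. The minimal element $W$ of $\mathcal S$ is $G$-invariant, since it is unique. It is a minimal lc centre of some pair $(Z,\Delta+\delta_mD)$. By Theorem~\ref{theorem: centres}(3), there is a klt pair $(W,\Delta_W)$ with
$$-(K_W+\Delta_W)\sim_\Q(\lambda-\delta_m)L|_W,\qquad \lambda-\delta_m>\frac{d-1}{n}\geq\frac{\dim W}{n}.$$
This contradicts the choice of $Z$ and proves the claim.

Let $x\in Z$ be a smooth point. Choose a basis of $H^0(Z,mL)$ compatible with the order of vanishing at $x$, and let $D$ be its divisor. The pair $(Z,\Delta+\frac1nD)$ is lc, so $\mathrm{mult}_xD\leq nd\leq n^2$. Hence at least half of the basis vectors vanish at $x$ to order at most $2mn^2$. These vectors are linearly independent modulo $\fm_x^{2mn^2+1}$. Therefore
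$$h^0(Z,mL)\leq 2\binom{2mn^2+d}{d}.$$
Letting $m\to\infty$, we get $L^d\cdot Z\leq 2(2n^2)^d$.
\end{proof}

Applying Corollary~\ref{corollary: nilpotent} to this subvariety, we obtain Theorem~\ref{theorem:B} for nilpotent groups.

\begin{cor}\label{corollary: nilpotent fano}
A finite nilpotent group acting on a smooth Fano variety of dimension at most $n$ has an orbit of length $n^{O(n)}$. \qed
\end{cor}

\section{Arbitrary finite groups}\label{section: general}
Let $\X$ be a smooth Fano variety of dimension $n$ with an action of a finite group~$G$. Let $Z\subset\X$ be the subvariety from Proposition~\ref{proposition: subvariety}, and set $\Gamma=\Lin(Z,-K_\X|_Z)$. Restriction to $Z$ defines a homomorphism $G\to\Gamma$.

\begin{lmm}\label{lemma: components}
We have $|\pi_0\Gamma|=n^{O(n)}$.
\end{lmm}

\begin{proof}
By Theorem~\ref{theorem: groups}(2), $\pi_0\Gamma$ is a quotient of a finite subgroup of $\Gamma$. By Theorem~\ref{theorem: groups}(3), it has no section $(\Z/2)^{2n+1}$. In view of Lemma~\ref{lemma: order}, it suffices to show that every nilpotent subgroup $Q\subset\pi_0\Gamma$ has order $n^{O(n)}$.

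By Lemma~\ref{lemma: lift}, $Q$ is the image of a finite nilpotent subgroup $H\subset\Gamma$. The degree of $Z$ is $n^{O(n)}$, so Corollary~\ref{corollary: nilpotent} gives a point $x\in Z$ with $[H:H_x]=n^{O(n)}$. The group $H_x$ acts faithfully on $T_xZ$. This space lies in $T_x\X$, so its dimension is at most $n$. By Theorem~\ref{theorem: groups}(1), $H_x$ has an abelian subgroup $A$ of index $n^{O(n)}$. By Proposition~\ref{proposition: abelian}, the image of $A$ in $Q$ has order $n^{O(n)}$. Multiplying the three bounds, we get $|Q|=n^{O(n)}$.
\end{proof}

\begin{prop}\label{proposition: orbit}
The group $G$ has an orbit in $\X$ of length $n^{O(n)}$.
\end{prop}

\begin{proof}
Let $G_1\subset G$ be the preimage of the identity component $\Gamma^0$. It has index $n^{O(n)}$ by Lemma~\ref{lemma: components}. Let $O\subset Z$ be a closed $\Gamma^0$-orbit. If $O$ is a point, we are done. Otherwise $O$ is a flag variety, and in particular a smooth Fano variety of dimension at most $n$.

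The image $S$ of $\Gamma^0$ in $\aut(O)$ is a product of adjoint simple groups. Its rank is at most $n$, since a maximal torus acts faithfully on $O$. A simple Lie algebra of rank $l$ has a non-trivial representation of dimension at most $31l$, the extreme case being $E_8$. So $S$ is the quotient of a subgroup of $GL_{31n}(\Co)$ by a finite central subgroup.

By Theorem~\ref{theorem: groups}(1), there is a subgroup $G_2\subset G_1$ of index $n^{O(n)}$ whose image in $S$ is abelian. By Corollary~\ref{corollary: nilpotent fano} applied to $O$, a subgroup of $G_2$ of index $n^{O(n)}$ fixes a point of $O\subset\X$.
\end{proof}

\begin{cor}\label{corollary: hurwitz}
Let $\X$ be a smooth Fano variety of dimension $n$. Then $|\pi_0\aut(\X)|\leq n^{O(n)}(-K_\X)^n$.
\end{cor}

\begin{proof}
By Theorem~\ref{theorem: groups}(2), there is a finite subgroup $G\subset\aut(\X)$ which maps onto $\pi_0\aut(\X)$. By Proposition~\ref{proposition: orbit}, there is a point $x\in\X$ with $[G:G_x]=n^{O(n)}$. The group $G_x\subset GL(T_x\X)$ has an abelian subgroup $A$ of index $n^{O(n)}$. By Proposition~\ref{proposition: abelian}, applied now to $\X$ itself, the image of $A$ in $\pi_0\aut(\X)$ has order at most $((n+1)\mu)^n(-K_\X)^n$.
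\end{proof}

\begin{cor}\label{corollary: rank one}
If $\X$ has Picard rank $1$ or admits a K\"ahler--Einstein metric, then $|\pi_0\aut(\X)|=n^{O(n)}$.
\end{cor}

\begin{proof}
In the first case $(-K_\X)^n\leq (n(n+1))^n$ by the theorem of Campana, Nadel and Koll\'ar--Miyaoka--Mori, see~\cite[Section~V.2]{Kol96}. In the second case $(-K_\X)^n\leq(n+1)^n$ by~\cite{Fuj18}.
\end{proof}

\section{Hypersurfaces of bidegree \texorpdfstring{$(1,2)$}{(1,2)} over a toric base}\label{section: examples}
Fix $k\geq 1$, and set $r=k+5$, $m=2k+r$, and $n=m+2r-1=5k+14$. We construct a smooth family of Fano varieties over $\PP^m$ and pull it back along a toric morphism of large degree. Towers of projective bundles like the one below were used by Debarre~\cite{Deb01} to produce Fano varieties of large degree. For a vector bundle $\mathcal E$, we write $\PP(\mathcal E)$ for the variety of its rank one quotients.

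Let $B_0$ be a point and $H_0=0$. For $1\leq i\leq k$, let
$$B_i=\PP\big(\Oh^{\oplus 2}\oplus\Oh(2H_{i-1})\big)\to B_{i-1},$$
with tautological class $H_i$. Finally, let $B=\PP(\Oh^{\oplus r}\oplus\Oh(H_k))\to B_k$, with tautological class $H$. We omit pullbacks from the notation. Then $B$ is a smooth toric variety of dimension $m$, the classes $H_i$ and $H$ are globally generated, and
\begin{equation}\label{equation: canonical base}
-K_B=H_1+\dots+H_{k-1}+2H_k+(r+1)H.
\end{equation}
The classes $H_i-2H_{i-1}$ and $H-H_k$ are effective. Hence so are all the classes $H-H_i$.

We choose $2i+1$ sections of $H_i$ without common zeros, starting from the section $1$ on $B_0$. On $B_i$ we take the two sections coming from $\Oh^{\oplus 2}$, and those coming from the squares of the sections chosen on $B_{i-1}$. On $B$ we take the $r$ sections coming from $\Oh^{\oplus r}$, and those coming from the sections chosen on $B_k$. This defines a morphism $\phi\colon B\to\PP^m$ with $\phi^*h=H$, where $h$ is the hyperplane class. On the dense tori it has the form
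$$(u_1,\dots,u_m)\mapsto\big(u_1^{2^{k-1}},u_2^{2^{k-1}},u_3^{2^{k-2}},u_4^{2^{k-2}},\dots,u_{2k-1},u_{2k},u_{2k+1},\dots,u_m\big).$$
The kernel $A$ of this isogeny acts faithfully on $B$ over $\PP^m$, and
$$|A|=\deg\phi=2^{k(k-1)}.$$

Next, consider the variety
$$P=\PP\big(\Oh(2h)\oplus\Oh^{\oplus r}\big)\times_{\PP^m}\PP\big(\Oh\oplus\Oh(h)^{\oplus r}\big)$$
of dimension $n+1$. Let $\xi$ and $\eta$ be the tautological classes of the two factors; both are globally generated. We have fibre coordinates $x_0$ of class $\xi-2h$ and $x_1,\dots,x_r$ of class $\xi$ on the first factor. On the second factor we have $y_0$ of class $\eta$ and $y_1,\dots,y_r$ of class $\eta-h$.

Let $\tau_0,\dots,\tau_m$ be the coordinates on $\PP^m$. For $1\leq i<j\leq r$, choose $t_{ij}\in\{\tau_0^2,\dots,\tau_m^2\}$ so that
$$t_{12}=\dots=t_{1r}=t_{23}=\tau_0^2$$
and each of $\tau_1^2,\dots,\tau_m^2$ occurs. This is possible because $\binom r2-r\geq m$. Let $\mathcal F\subset P$ be the divisor of class $\xi+2\eta-2h$ given by
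\begin{equation}\label{equation: family}
x_0\Big(y_0^2+\sum_{1\leq i<j\leq r}t_{ij}y_iy_j\Big)+x_1y_1^2+\dots+x_ry_r^2=0.
\end{equation}
We set $\X=\mathcal F\times_{\PP^m}B$. The group $A$ acts faithfully on $\X$.

\begin{lmm}\label{lemma: example fano}
The variety $\X$ is a smooth Fano variety of dimension $n$, and $(-K_\X)^n\leq(6n)^n|A|$.
\end{lmm}

\begin{proof}
For any values of the $t_{ij}$, the $r+1$ quadrics in $y$ which appear in~\eqref{equation: family} have no common zero in $\PP^r$. They are the partial derivatives with respect to the $x_i$, so $\mathcal F\to\PP^m$ is smooth. Hence $\X$ is smooth of dimension $n$. By adjunction, $-K_{\mathcal F/\PP^m}=r\xi+(r-1)\eta-rh$. Using~\eqref{equation: canonical base}, we get
$$-K_\X=H_1+\dots+H_{k-1}+2H_k+H+r\xi+(r-1)\eta.$$
All the summands are globally generated, and every curve has positive degree on at least one of them. So $-K_\X$ is ample.

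Set $\theta=h+\xi+\eta$. This class is nef, and $r\theta+K_\X$ is effective on $\X$. The class $2\theta-[\mathcal F]=\xi+4h$ is nef on $P$. Therefore
$$(-K_\X)^n\leq r^n|A|\,(\theta^n\cdot\mathcal F)\leq 2r^n|A|\,\theta^{n+1}.$$
The only non-zero monomials of degree $n+1$ on $P$ are
$$h^{m-i-j}\xi^{r+i}\eta^{r+j}=2^i\binom{r-1+j}{j}\leq 2^{n+1},\qquad i,j\geq 0,\ i+j\leq m.$$
So $\theta^{n+1}\leq 6^{n+1}$ and $(-K_\X)^n\leq 12(6r)^n|A|$. It remains to note that $n\geq 3r$.
\end{proof}

Over the dense torus of $\PP^m$ we normalise $\tau_0=1$. The fibres of $\mathcal F$ are then hypersurfaces $F_t\subset\PP^r\times\PP^r$, where all the numbers $t_{ij}$ are non-zero and $t_{1j}=t_{23}=1$. Call such collections $t$ \emph{normalised}.

\begin{lmm}\label{lemma: isomorphisms}
For a normalised $t$, there are only finitely many pairs consisting of a normalised $t'$ and an isomorphism $F_t\to F_{t'}$.
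\end{lmm}

\begin{proof}
By the Lefschetz theorem, $\mathrm{Pic}(F_t)$ is freely generated by $\xi$ and $\eta$. These classes span the nef cone, since both projections have fibres of positive dimension. They cannot be interchanged, because $-K_{F_t}=r\xi+(r-1)\eta$. So an isomorphism is given by a linear substitution in $x$ and a linear substitution in $y$. The latter carries the span of the $r+1$ quadrics of $F_{t'}$ to the corresponding span for $F_t$, and it determines the isomorphism.

Up to scalars, the only quadrics of rank one in either span are $y_1^2,\dots,y_r^2$. So $y_i\mapsto\lambda_iy_{\sigma(i)}$ for $i\geq 1$, where $\sigma$ is a permutation. No quadric in the span contains a monomial $y_0y_i$ with $i\geq 1$. Hence $y_0$ is sent to a multiple of itself, and we rescale so that $y_0\mapsto y_0$. Then, with the convention $t_{ji}=t_{ij}$,
$$\lambda_i\lambda_jt'_{ij}=t_{\sigma(i)\sigma(j)}.$$
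For a given $\sigma$, the equations with $t'_{1j}=t'_{23}=1$ determine $(\lambda_1,\dots,\lambda_r)$ up to a common sign. The remaining equations then determine $t'$.
\end{proof}

\begin{cor}\label{corollary: examples}
The group $\aut(\X)$ is finite. Its order is at least $2^{k(k-1)}$ and at least $(6n)^{-n}(-K_\X)^n$.
\end{cor}

\begin{proof}
The inequalities follow from $A\subset\aut(\X)$ and Lemma~\ref{lemma: example fano}. The projection $\X\to B$ is smooth and proper with connected fibres. By Blanchard's lemma~\cite[Proposition~4.2.1]{BSU13}, it is equivariant for an action of $\aut^0(\X)$ on $B$. Let $b$ be a point of the dense torus of $B$. The fibres over the orbit of $b$ are all isomorphic, and the map from the dense torus to normalised collections has finite fibres. By Lemma~\ref{lemma: isomorphisms}, the orbit meets the dense torus in a finite set. The orbit is irreducible, so it equals $\{b\}$. Thus $\aut^0(\X)$ acts on the fibre over $b$. This action is trivial, again by Lemma~\ref{lemma: isomorphisms}. Such fibres are dense in $\X$, so $\aut^0(\X)$ is trivial.
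\end{proof}

\begin{rmk}
The last assertion of Theorem~\ref{theorem:C} follows. Indeed, suppose that Theorem~\ref{theorem:A}(1) held with the exponent $1-\varepsilon$, where $0<\varepsilon\leq 1$. Then Corollary~\ref{corollary: examples} would give $2^{\varepsilon k(k-1)}\leq|\aut(\X)|^\varepsilon\leq n^{Cn}(6n)^n$. This fails for large $k$.
\end{rmk}

\end{document}
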